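\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[A maximum principle for the Boltzmann equation]{A maximum principle and global bounds for the Boltzmann equation with very soft potentials in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\gamma<0$ the spatially homogeneous Boltzmann equation with kernel $|v-v_*|^\gamma b(\cos\Theta)$ does not blow up in $L^\infty$ if the dimension is large enough in terms of $\gamma$. The data are arbitrarily large and the angular kernel is arbitrary, with or without cut-off. The result includes the range $\gamma+2s<-2$, where the Fisher information is supercritical. It follows from a new Lyapunov functional, which is equivalent to a Morrey norm. As applications, we construct global bounded solutions and obtain $L^\infty$ estimates in terms of mass, energy, entropy and one moment.
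\end{abstract}
\maketitle

This paper is about $L^\infty$ estimates for the Boltzmann equation with soft potentials of arbitrary strength. Our main result is a maximum principle for the concentration of mass, which holds when the dimension is large compared with the singularity of the kernel.

The spatially homogeneous Boltzmann equation for a density $f(t,v)\geq 0$, $v\in\R^d$, reads
\begin{equation}\label{eq:boltzmann}
\partial_t f=Q(f,f),\qquad f(0,\cdot)=f_0,
\end{equation}
with the collision operator
\[
Q(f,f)(v)=\int_{\R^d}\int_{\Sp^{d-1}}\big(f(v')f(v_*')-f(v)f(v_*)\big)\,|v-v_*|^\gamma\, b(\cos\Theta)\dd\sigma\dd v_*
\]
and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \cos\Theta=\sigma\cdot\frac{v-v_*}{|v-v_*|}.
\]
We take $-d<\gamma<0$. After the usual symmetrization, $b\geq0$ is supported in $0<\Theta\leq\pi/2$. We write
\[
\tau=\sin^2(\Theta/2)\in(0,\tfrac12],\qquad \dd\beta(\Theta)=|\Sp^{d-2}|\sin^{d-2}(\Theta)\,b(\cos\Theta)\dd\Theta .
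\]
Our only standing assumption on $b$ is that the momentum transfer is finite,
\begin{equation}\label{ass:b}
A_b:=\int\tau\dd\beta<\infty .
\end{equation}
It covers all cut-off kernels, as well as the non-cutoff kernels with
\begin{equation}\label{ass:noncutoff}
c_b^{-1}\Theta^{-1-2s}\leq\sin^{d-2}(\Theta)\,b(\cos\Theta)\leq c_b\Theta^{-1-2s},\qquad s\in(0,1).
\end{equation}

Under \eqref{ass:noncutoff}, solutions are bounded for positive times if $\gamma+2s>0$, see \cite{Sil16}. For very soft potentials, $\gamma+2s<0$, Chaker and Silvestre \cite{CS} showed that the entropy dissipation controls a weighted norm in $L^{d/(d-2s)}$. They pointed out that no method was known to produce an $L^\infty$ estimate in this range. Their inequality led to the partial regularity theorem of \cite{GIS}. Guillen and Silvestre \cite{GS} then discovered that the Fisher information decreases along the Landau equation, and Imbert, Silvestre and Villani \cite{ISV} proved the same for a large class of Boltzmann kernels. This settled the question for the inverse power laws in three dimensions; see also \cite{DGJ} for rough data.

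The Fisher information has a limit of its own. A portion of gas of mass $m$ contained in a ball of radius $R$ collides with itself at the rate $mR^\gamma$, while the rest of the gas disperses it at the rate $R^{-2s}$. A bound on the Fisher information gives $m\lesssim R^2$, so it is subcritical only when
\begin{equation}\label{eq:threshold}
\gamma+2s>-2,
\end{equation}
and for cut-off kernels only when $\gamma>-2$. The same threshold appears in \cite{CS}, and the regularity theory of \cite{Vil25} is confined to $\gamma+2s\geq-2$.\footnote{The global existence theorem of \cite{ISV} is worded for $d=3$ and all $\gamma\in(-3,0]$. It relies on a continuation criterion in $L^r$ with $r>3/(3+\gamma+2s)$, and the Fisher information gives $r=3$. The argument therefore needs \eqref{eq:threshold}, which all inverse power laws satisfy.} To our knowledge, no global $L^\infty$ bound for large data has been proved for $\gamma+2s<-2$, in any dimension.

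We obtain the bound $m\lesssim R^{2p}$ with $p$ as large as we wish, provided that $d$ is large. To state it, we introduce the Morrey norm
\[
[f]_p=\sup_{w\in\R^d,\ R>0}R^{-2p}\int_{B_R(w)}f\dd v .
\]
It is finite for $f\in L^1\cap L^\infty$ when $2p\leq d$. For a function $\varphi$, let $\Delta_\Theta\varphi(v,v_*)$ be the average of $\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)$ over the directions $\sigma$ with deviation angle $\Theta$. The vector $v'-v=v_*-v_*'$ has squared length $\tau|v-v_*|^2$ and average $-\tau(v-v_*)$. Hence
\begin{equation}\label{eq:taylor}
|\Delta_\Theta\varphi|\leq2\tau|v-v_*|^2\|D^2\varphi\|_{L^\infty}.
\end{equation}
A \emph{bounded solution} on $[0,T]$ is a function $f\geq0$ whose mass, energy and $L^\infty$ norm are bounded on $[0,T]$, and such that
\begin{equation}\label{eq:weak}
\int f(t)\varphi\dd v-\int f_0\varphi\dd v=\frac12\int_0^t\!\!\int\!\!\iint f(v)f(v_*)|v-v_*|^\gamma\Delta_\Theta\varphi\dd v\dd v_*\dd\beta\dd t'
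\end{equation}
for all $t\in[0,T]$ and all $\varphi\in C^2(\R^d)$ with bounded second derivatives. Such solutions conserve mass and energy. We call $f$ a \emph{classical solution} if $f$, $\partial_tf$, $\nabla f$ and $D^2f$ are continuous and decay faster than any power of $|v|$, uniformly on $[0,T]$.

\begin{theorem}\label{thm:main}
For every $p>0$ there is a dimension $d_0(p)$ with the following property. Let $d\geq d_0(p)$, $-p\leq\gamma<0$, and let $b$ satisfy \eqref{ass:b}. Then every bounded solution of \eqref{eq:boltzmann} on $[0,T]$ satisfies
\[
[f(t)]_p\leq4^{p+1}[f_0]_p\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

There is no smallness condition, and neither $d_0$ nor the constant depends on $b$ or $T$. The estimate controls the collision frequency $f*|\cdot|^\gamma$. This quantity is the coefficient of the reaction term in the collision operator. It also governs the uniqueness criterion of \cite{FG} and, roughly speaking, the error term in the coercivity estimate of \cite{GrSt}. Once it is bounded, blow-up in $L^\infty$ is impossible. We set
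\[
C_b=\int\big((1-\tau)^{-(d+\gamma)/2}-1\big)\dd\beta\leq2^dA_b .
\]

\begin{theorem}\label{thm:global}
Let $\gamma<0$, $d\geq d_0(|\gamma|)$, and let $b$ satisfy \eqref{ass:b}. For every bounded $f_0\geq0$ with finite mass and energy, \eqref{eq:boltzmann} has a solution on $[0,\infty)$, bounded on finite time intervals, such that
\begin{equation}\label{eq:globalbounds}
\big\|f(t)*|\cdot|^\gamma\big\|_{L^\infty}\leq\Lambda:=C\big(\|f_0\|_{L^1}[f_0]_{|\gamma|}\big)^{1/2},\qquad \|f(t)\|_{L^\infty}\leq e^{C_b\Lambda t}\|f_0\|_{L^\infty}.
\end{equation}
The constant $C$ depends only on $\gamma$. Every classical solution satisfies \eqref{eq:globalbounds} as long as it exists. If $b$ is integrable, the bounded solution is unique, and it is $C^\infty$ when all derivatives of $f_0$ belong to $L^1\cap L^\infty$.
\end{theorem}

Without cut-off, the dependence on $\|f_0\|_{L^\infty}$ can be removed. Suppose that for all $t\in[0,T]$,
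\begin{equation}\label{ass:hydro}
0<m_0\leq\int f\dd v\leq M_0,\qquad\int f|v|^2\dd v\leq E_0,\qquad\int f\log f\dd v\leq H_0,\qquad\int f\langle v\rangle^q\dd v\leq M_q .
\end{equation}

\begin{theorem}\label{thm:smoothing}
Assume \eqref{ass:noncutoff}, $\gamma+2s<0$ and $d\geq d_0(|\gamma|)$. Let $f$ be a bounded solution satisfying \eqref{ass:hydro} with $q=1+d|\gamma+2s|/(2s)$. Then
\[
\big\|f(t)*|\cdot|^\gamma\big\|_{L^\infty}\leq C\big(1+t^{-|\gamma|/(2s)}\big)\qquad\text{for }t\in(0,T].
\]
If $f$ is a classical solution, then also
\[
\|f(t)\|_{L^\infty}\leq C\big(1+t^{-d|\gamma|/(4s^2)}\big).
\]
The constant $C$ depends only on $d$, $\gamma$, $s$, $c_b$ and the bounds in \eqref{ass:hydro}.
\end{theorem}

For classical solutions, the first three conditions in \eqref{ass:hydro} need only be checked at $t=0$. When $\gamma\geq-4$, the same is true of the last one on bounded time intervals, by \cite{CCL}.

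The restriction on the dimension is essential to our proof. We have not tried to optimize $d_0(p)$, and the value that the argument gives is large. In particular, we do not settle the range $\gamma+2s\leq-2$ in three dimensions, and we say nothing about the inhomogeneous equation. For non-integrable $b$ we also leave aside uniqueness and higher regularity of bounded solutions.

The proof uses neither the entropy dissipation nor the Fisher information. Its starting point is the computation behind the inequalities of Povzner \cite{Pov,MW}: a collision replaces the energies of two particles by convex combinations of them, plus a fluctuation of mean zero. The relative variance of the fluctuation is of order $1/d$. Consequently, convex functions of $|v-w|^2$ almost decrease, and decreasing convex functions detect concentration near $w$. This alone is not enough. The error of order $1/d$ is multiplied by the collision frequency, which is the quantity we want to bound. Moreover, for a cold and isolated Maxwellian the error cancels the main term exactly.

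To overcome this, we maximize over all centers, all scales, and a sequence of test functions. The sequence leads from a convex function to the collision invariant $1-|v|^2$, and each member carries a small penalty. If one member is optimal, then comparison with the next one shows that there is some mass outside of the core. Collisions with this mass heat the core. Comparison with the previous member shows that the outer mass is too small to do any harm by colliding with itself. Barriers for the mass of balls were used for radial solutions of the Landau equation by Gualdani and Guillen \cite{GG}, and pointwise barriers appear in \cite{Sil16,GHS}. We have not seen a family of test functions of this kind elsewhere.

\subsection*{Notation}
We fix $p\geq|\gamma|$ and write $\alpha=|\gamma|/2\leq p/2$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $p$. In particular, they do not depend on $d$. We write $A\approx B$ if $cA\leq B\leq CA$. We also set $\psi^-=\max(-\psi,0)$ and $\langle v\rangle=(1+|v|^2)^{1/2}$.

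\subsection{Applications to the Cauchy problem}
We first explain how Theorem \ref{thm:main} gives Theorem \ref{thm:global}. The link is the following standard inequality, which is also used in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:potential}
Let $f\geq0$, let $S\subset\R^d$ be measurable and $m=\int_Sf\dd v$. Then for every $v_*\in\R^d$,
\[
\int_Sf(v)|v-v_*|^\gamma\dd v\leq C[f]_p^{\alpha/p}\,m^{1-\alpha/p}.
\]
\end{lemma}

\begin{proof}
The region $|v-v_*|\geq\rho$ contributes at most $m\rho^{-2\alpha}$. Summing over dyadic annuli, the rest contributes at most $C[f]_p\rho^{2p-2\alpha}$. Choose $\rho^{2p}=m/[f]_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Theorem \ref{thm:main} and Lemma \ref{lem:potential} with $p=|\gamma|$, every bounded solution satisfies $\nu:=f*|\cdot|^\gamma\leq\Lambda$.

We use the cancellation lemma \cite[Lemma 1]{ADVW} in the form
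\begin{equation}\label{eq:cancel}
\iint\big(h(v_*')-h(v_*)\big)|v-v_*|^\gamma b(\cos\Theta)\dd\sigma\dd v_*=C_b\,(h*|\cdot|^\gamma)(v).
\end{equation}
If $f$ is a classical solution and $v$ is a maximum point of $f(t,\cdot)$, then $f(v')\leq f(v)$, and \eqref{eq:cancel} gives $Q(f,f)(v)\leq C_b\Lambda f(v)$. This proves \eqref{eq:globalbounds} for classical solutions.

Next, let $b$ be integrable, with $\beta_0=\int\dd\beta$. Let $X$ be the space of bounded functions with finite mass and energy. The gain and loss terms are bounded bilinear maps on $X$ and on $L^1\cap L^\infty$. For the $L^\infty$ norm this follows from \eqref{eq:cancel}, and for the integral norms from the pre-post collisional change of variables. Picard iteration gives a nonnegative local solution in $C^1_tX$, which can be continued while it stays bounded. Let $\eta>0$ and $U(t)=(1+\eta)e^{C_b\Lambda t}\|f_0\|_{L^\infty}$. As long as $f\leq U$, the gain term is at most $(\beta_0+C_b)\nu U$, and so
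\[
\partial_t(U-f)\geq-\beta_0\nu\,(U-f).
\]
Hence $U-f\geq\eta\|f_0\|_{L^\infty}e^{-\beta_0\Lambda t}$, and $f$ never reaches $U$. Letting $\eta\to0$, we see that the solution is global and satisfies \eqref{eq:globalbounds}.

Uniqueness follows from $\|Q(f,f)-Q(h,h)\|_{L^1}\leq4\beta_0\Lambda\|f-h\|_{L^1}$ for two bounded solutions $f$ and $h$. Since $Q$ commutes with translations, each derivative of $f$ solves a linear equation in $L^1\cap L^\infty$, with a source that involves only derivatives of lower order. Smoothness is therefore propagated.

For general $b$, let $f_n$ be the solution for the kernel $b\one_{\{\Theta\geq1/n\}}$. The bounds \eqref{eq:globalbounds} hold uniformly in $n$. By \eqref{eq:taylor}, the functions $t\mapsto\int f_n\varphi$ are locally equi-Lipschitz for each $\varphi\in C^2_c$. Along a subsequence, $f_n(t)$ thus converges weakly in $L^1$ for every $t$. The kernel $|v-v_*|^\gamma\int\Delta_\Theta\varphi\dd\beta$ is bounded by a multiple of $|v-v_*|^{\gamma+2}$, which is locally integrable and grows less than quadratically. Since also $\int_{\Theta<1/n}\tau\dd\beta\to0$, we can pass to the limit in \eqref{eq:weak} and \eqref{eq:globalbounds}. Truncation and dominated convergence extend \eqref{eq:weak} to all $\varphi$ with bounded second derivatives.
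\end{proof}

Our estimates are proved for each angle separately, so they also apply to the Landau equation
\[
\partial_tf=\sum_{i,k}(a_{ik}*f)\,\partial_{ik}f+(d-1)(d+\gamma)\,(f*|\cdot|^\gamma)\,f,\qquad a_{ik}(z)=|z|^\gamma\big(|z|^2\delta_{ik}-z_iz_k\big).
\]
Here the Fisher information is supercritical when $\gamma<-4$.

\begin{corollary}\label{cor:landau}
Let $\gamma<0$ and $d\geq d_0(|\gamma|)$. Every classical solution of the Landau equation satisfies \eqref{eq:globalbounds}, with $C_b$ replaced by $(d-1)(d+\gamma)$.
\end{corollary}

\begin{proof}
The weak form of the Landau equation is \eqref{eq:weak} with $\int\Delta_\Theta\varphi\dd\beta$ replaced by $2(d-1)\lim_{\Theta\to0}\tau^{-1}\Delta_\Theta\varphi$. We divide the inequality of Proposition \ref{prop:main} below by $\tau$, drop the negative term, and let $\Theta\to0$, using \eqref{eq:taylor} for domination. The proof of Theorem \ref{thm:main} then applies without change. Lemma \ref{lem:potential} and the classical maximum principle give the claim.
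\end{proof}

\section{Concentration estimates}

We begin by defining the Lyapunov functional. Throughout this section,
\[
x=|v|^2,\qquad x_*=|v_*|^2,
\]
and a function $\psi$ on $[0,\infty)$ is identified with the radial function $\psi(|v|^2)$.

Let $\delta=4^{-p-2}$. Fix a smooth probability density $\varrho$ supported in $[1-\delta,1+\delta]$ and symmetric about $1$. The first test function is
\[
\psi_0(x)=\int(y-x)_+\,\varrho(y)\dd y .
\]
It is convex and nonincreasing, equals $1-x$ on $[0,1-\delta]$, vanishes on $[1+\delta,\infty)$, and satisfies $\psi_0\geq(1-x)_+$.

Next, fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi(y)=y^{-p-1}$ for $y\geq2$. We set $K_j=16^j$ for $j\geq0$, and
\[
\psi_j(x)=(1-x)\,\chi(x/K_j)\qquad\text{for }j\geq1 .
\]
Then $\psi_0\geq\psi_1\geq\psi_2\geq\cdots$. For $j\geq1$ and $K=K_j$, the function $\psi_j$ is affine on $[0,K]$, and
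\begin{equation}\label{eq:psij}
|\psi_j''(x)|\leq\frac CK\min\Big(1,\Big(\frac Kx\Big)^{p+2}\Big),\qquad\psi_j^-(x)\approx x\min\Big(1,\Big(\frac Kx\Big)^{p+1}\Big)\quad\text{for }x\geq2 .
\end{equation}
In particular, $\psi_j^-(x)\approx K^{p+1}x^{-p}$ for $x\geq K/8$.

The penalties are
\[
\eps_j=\eps K_j^{-p-1},\qquad j\geq0,
\]
where $\eps\in(0,1)$ will be chosen in terms of $p$. The constants $c$ and $C$ do not depend on $\eps$ or $j$. For $w\in\R^d$, $\lambda>0$ and $J\geq1$, we define
\[
\Phi_{j,w,\lambda}(f)=\frac{\lambda^{-p}}{1+\eps_j}\int f(v)\,\psi_j\Big(\frac{|v-w|^2}\lambda\Big)\dd v,\qquad N_J(f)=\sup_{0\leq j\leq J}\ \sup_{w,\lambda}\Phi_{j,w,\lambda}(f).
\]
We have $\psi_j\leq\psi_0\leq\one_{[0,2]}$, and $\psi_0(x/2)\geq\frac12$ for $x\leq1$. Hence
\begin{equation}\label{eq:equiv}
2^{-p-2}[f]_p\leq N_J(f)\leq2^p[f]_p .
\end{equation}
We will show that $\sup_JN_J(f(t))$ is nonincreasing in time. The key step is the following inequality at a maximum.

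\begin{proposition}\label{prop:main}
There are $\eps$ and $d_0\geq4p+18$, depending only on $p$, such that the following holds for $d\geq d_0$. Let $f\geq0$ be bounded, with finite mass and energy. Suppose that for some $0\leq j\leq J$,
\begin{equation}\label{ass:max}
N_J(f)=\Phi_{j,0,1}(f)=1 .
\end{equation}
Then for every $\Theta\in(0,\pi/2]$,
\[
\mathcal Q_\Theta:=\iint_{x\leq x_*}f(v)f(v_*)|v-v_*|^\gamma\Delta_\Theta\psi_j\dd v\dd v_*\leq-c\int_{x\geq2K_j}f(v)\min(\tau x,1)\,x^{-\alpha}\dd v+C\tau\eps_J .
\]
\end{proposition}

We prove Proposition \ref{prop:main} after four lemmas. The first one records what \eqref{ass:max} says about the distribution of mass.

\begin{lemma}\label{lem:max}
Assume \eqref{ass:max}. Then $[f]_p\leq2^{p+2}$, and the following statements hold.
\begin{enumerate}
\item[(i)] If $j=0$, then $\int_{x\leq1-2\delta}f\geq\frac12$. If $j\geq1$, then $\int f\,(1-x)_+\geq1$.
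\item[(ii)] If $j\geq1$, then $\int f\psi_j^-\leq\eps$ and $\int_{x\geq K_j/8}f\psi_j^-\leq C\eps_j$.
\item[(iii)] If $j<J$, then $\int f\,(\psi_j-\psi_{j+1})\geq\eps_j/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $[f]_p$ is \eqref{eq:equiv}. By \eqref{ass:max}, we have $\int f\psi_j=1+\eps_j$ and
\begin{equation}\label{eq:compare}
\int f\,(\psi_i-\psi_j)\leq\eps_i-\eps_j\qquad\text{for }0\leq i\leq J .
\end{equation}

(i) For $j\geq1$, use $\psi_j\leq(1-x)_+$. For $j=0$, note that $\psi_0\leq2\delta\one_{\{x\leq2\}}$ when $x\geq1-2\delta$. This region contributes at most $2\delta\cdot2^{p+2}2^p=\frac12$ to $\int f\psi_0$. Elsewhere $\psi_0\leq1$.

(ii) The first bound is \eqref{eq:compare} with $i=0$, because $\psi_0-\psi_j\geq\psi_j^-$. For the second one, we claim that $\psi_{j-1}-\psi_j\geq\frac12\psi_j^-$ when $x\geq K_j/8$. This is clear for $j=1$. For $j\geq2$, it follows from $\chi(16y)=(16y)^{-p-1}\leq\frac12\chi(y)$ for $y\geq1/8$. We now take $i=j-1$ in \eqref{eq:compare} and use $\eps_{j-1}=16^{p+1}\eps_j$.

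(iii) Take $i=j+1$ in \eqref{eq:compare}.
\end{proof}

We turn to the effect of a single collision. Let $x\leq x_*$, and set
\[
a=(1-\tau)x+\tau x_*,\qquad a_*=\tau x+(1-\tau)x_* .
\]
Then $x\leq a\leq a_*\leq x_*$. Write $\sigma=\cos\Theta\,\frac{v-v_*}{|v-v_*|}+\sin\Theta\,\omega$, where $\omega$ is uniformly distributed on the unit sphere of $(v-v_*)^\perp$. Expanding $|v'|^2$, we find
\[
|v'|^2=a+Z,\qquad|v_*'|^2=a_*-Z,\qquad Z=\sin\Theta\,\big(xx_*-(v\cdot v_*)^2\big)^{1/2}\,\eta,
\]
where $\eta$ is distributed as one coordinate of a uniform point on $\Sp^{d-2}$. Since $\sin^2\Theta=4\tau(1-\tau)$,
\begin{equation}\label{eq:Z}
\E Z=0,\qquad Z^2\leq4\tau xx_*\eta^2,\qquad|Z|\leq a|\eta|\leq a_*|\eta| .
\end{equation}
We decompose $\Delta_\Theta\psi=D\psi+R\psi$, where $D\psi$ is the value that we would get with $Z=0$:
\begin{equation}\label{eq:D}
D\psi=\psi(a)+\psi(a_*)-\psi(x)-\psi(x_*)=-\int_x^{x_*}\psi''(y)\min\big(y-x,\ x_*-y,\ \tau(x_*-x)\big)\dd y .
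\end{equation}
It suffices to check the second equality for affine functions and for the functions $(\,\cdot\,-y)_+$, where it is immediate. The remainder $R\psi$ is small in high dimension.

\begin{lemma}\label{lem:noise}
Let $1\leq n\leq p+3$ and $d\geq4p+18$. If $|\psi''(y)|\leq AK^{-1}\min(1,(K/y)^n)$ for all $y>0$, then for $x\leq x_*$,
\[
|R\psi|\leq\frac{CA}d\,\min\Big(\frac{\tau x_*}K,1\Big)\ x\min\Big(1,\Big(\frac Kx\Big)^{n-1}\Big).
\]
Moreover, $R\psi=0$ if $\psi$ is affine on $[0,2x_*]$.
\end{lemma}

\begin{proof}
The last statement holds because $\E Z=0$ and the outgoing energies lie in $[0,x+x_*]$.

Let $k=\lceil p\rceil+3$, so that $d\geq4k+2$. The variable $\eta^2$ has the Beta distribution with parameters $\frac12$ and $\frac{d-2}2$. The Beta function satisfies $B(\frac32,y)=B(\frac12,y)/(2y+1)$, and $B(\frac12,y-1)\leq2B(\frac12,y)$ for $y\geq\frac32$. Therefore
\[
\E\frac{\eta^2}{(1-|\eta|)^k}\leq2^k\,\E\frac{\eta^2}{(1-\eta^2)^k}=2^k\,\frac{B(\frac32,\frac{d-2}2-k)}{B(\frac12,\frac{d-2}2)}\leq\frac{4^k}{d-1-2k}\leq\frac Cd .
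\]
By \eqref{eq:Z}, every point $y$ between $a$ and $a+Z$, or between $a_*$ and $a_*-Z$, satisfies $y\geq a(1-|\eta|)$. Taylor's formula and \eqref{eq:Z} give
\[
|R\psi|\leq\frac AK\min\Big(1,\Big(\frac Ka\Big)^n\Big)\,\E\frac{Z^2}{(1-|\eta|)^k}\leq\frac{CA}d\,\frac{\tau xx_*}K\min\Big(1,\Big(\frac Ka\Big)^n\Big).
\]
To conclude, we use $a\geq\tau x_*$ in one of the factors $\min(1,K/a)$, and $a\geq x$ in the remaining ones.
\end{proof}

The next two lemmas bound $\Delta_\Theta\psi_j$ pointwise. In both of them, the negative term describes the heating of a slow particle by a fast one.

\begin{lemma}\label{lem:pointj}
Let $j\geq1$, $K=K_j$ and $d\geq4p+18$. Set $\xi(y)=\chi(y/K)$. For $x\leq x_*$,
\[
\Delta_\Theta\psi_j\leq-\frac12\big(1-\xi(x_*)\big)\min(\tau x_*,1)\,(1-x)_++C\min\Big(\frac{\tau x_*}K,1\Big)\one_{\{x_*\geq K/2\}}\Big(\psi_j^-(x)+\frac1d\one_{\{x\leq2\}}\Big).
\]
\end{lemma}

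\begin{proof}
By \eqref{eq:psij} and Lemma \ref{lem:noise} with $n=p+2$, the last term on the right-hand side controls $|R\psi_j|$. It remains to estimate $D\psi_j$. If $x_*\leq K$, then $D\psi_j=0$ and $\xi(x_*)=1$, so we may assume that $x_*>K$.

Suppose first that $x\geq K/8$. Then $(1-x)_+=0$. By \eqref{eq:D} and \eqref{eq:psij},
\[
|D\psi_j|\leq C\int_x^\infty K^{p+1}y^{-p-2}\min(y,\tau x_*)\dd y\leq CK^{p+1}x^{-p}\min\Big(1,\frac{\tau x_*}x\Big)\leq C\psi_j^-(x)\min\Big(1,\frac{\tau x_*}K\Big).
\]

Now suppose that $x<K/8$. Using $\xi(x)=1$ and $a+a_*=x+x_*$, we compute
\[
D\psi_j=-(a-1)\big(\xi(a)-\xi(x_*)\big)-(a_*-1)\big(\xi(a_*)-\xi(x_*)\big)+(x-1)\big(1-\xi(x_*)\big).
\]
The middle term is nonpositive, because $1<x_*/2\leq a_*\leq x_*$ and $\xi$ is nonincreasing. We distinguish two cases.
\begin{enumerate}
\item[(i)] If $a\leq K$, then $\xi(a)=1$. The other two terms add up to
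\[
-\tau(x_*-x)\big(1-\xi(x_*)\big)\leq-\tfrac12\tau x_*\big(1-\xi(x_*)\big).
\]
\item[(ii)] If $a>K$, then the first term is also nonpositive, and $\tau x_*\geq a-x\geq K/2$. Hence
\[
D\psi_j\leq(x-1)\big(1-\xi(x_*)\big)\leq-\big(1-\xi(x_*)\big)(1-x)_++2\min\Big(\frac{\tau x_*}K,1\Big)\psi_j^-(x).
\]
\end{enumerate}
In either case we obtain the stated bound.
\end{proof}

\begin{lemma}\label{lem:point0}
Let $d\geq4p+18$ and $H(x)=\psi_0(x)-(1-x)=\int(x-y)_+\varrho(y)\dd y$. For $x\leq x_*$,
\[
\Delta_\Theta\psi_0\leq\min(\tau x_*,1)\Big(-\delta\,\frac{H(x_*)}{x_*}\one_{\{x\leq1-2\delta\}}+\frac Cd\one_{\{x_*\geq1/4\}}\min\big(1,x^{-p-1}\big)\Big).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:noise} with $K=1$ and $n=p+3$ takes care of $R\psi_0$. Since $\psi_0''=\varrho\geq0$, we always have $D\psi_0\leq0$. Let $x\leq1-2\delta$ and $1-\delta\leq y\leq x_*$. Then each of the three numbers $y-x$, $x_*-y$ and $\tau(x_*-x)$ is at least $\delta\min(\tau x_*,1)(x_*-y)/x_*$. Inserting this in \eqref{eq:D} gives the negative term.
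\end{proof}

We now integrate these inequalities against $f(v)f(v_*)|v-v_*|^\gamma$.

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use two elementary facts: $|v-v_*|^\gamma\geq cx_*^{-\alpha}$ if $x\leq x_*$, and $|v-v_*|^\gamma\leq Cx_*^{-\alpha}$ if $x\leq x_*/4$. For the remaining shell, let
\[
S=\{v:\ x_*/4<x\leq x_*\},\qquad m=\int_Sf\dd v\leq Cx_*^p .
\]
Lemma \ref{lem:potential} and $\alpha\leq p/2$ give
\begin{equation}\label{eq:shell}
\int_Sf(v)|v-v_*|^\gamma\dd v\leq Cm^{1-\alpha/p}\leq Cm^{1/2}x_*^{p/2-\alpha}.
\end{equation}

\emph{The case $j\geq1$.} Let $K$ and $\xi$ be as in Lemma \ref{lem:pointj}. Fix $v_*$ with $x_*\geq K/2\geq8$. We claim that
\begin{equation}\label{eq:small}
\int_{x\leq x_*}f(v)|v-v_*|^\gamma\Big(\psi_j^-(x)+\frac1d\one_{\{x\leq2\}}\Big)\dd v\leq C\Big(\eps^{1/2}+\frac1d\Big)x_*^{-\alpha}.
\end{equation}
The region $x\leq x_*/4$ contains $\{x\leq2\}$. By Lemma \ref{lem:max}(ii), it contributes at most $C(\eps+1/d)x_*^{-\alpha}$. On $S$ we have $x\geq K/8$, and so $\psi_j^-\approx W:=K^{p+1}x_*^{-p}$. Lemma \ref{lem:max}(ii) gives $Wm\leq C\eps_j$. By \eqref{eq:shell}, the contribution of $S$ is at most
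\[
CWm^{1/2}x_*^{p/2-\alpha}\leq C\big(\eps_jWx_*^p\big)^{1/2}x_*^{-\alpha}=C\eps^{1/2}x_*^{-\alpha}.
\]
This proves \eqref{eq:small}.

From Lemma \ref{lem:pointj}, Lemma \ref{lem:max}(i) and \eqref{eq:small}, we obtain
\begin{equation}\label{eq:GB}
\mathcal Q_\Theta\leq-cG+C\Big(\eps^{1/2}+\frac1d\Big)P,
\end{equation}
where
\[
G=\int f\,\big(1-\xi(x)\big)\min(\tau x,1)\,x^{-\alpha}\dd v,\qquad P=\int_{x\geq K/2}f\min\Big(\frac{\tau x}K,1\Big)x^{-\alpha}\dd v .
\]
For $x\geq2K$ we have $1-\xi\geq\frac12$. By Lemma \ref{lem:max}(ii), the mass of $f$ in $\{K/2\leq x\leq2K\}$ is at most $C\eps_j/K$. Therefore
\begin{equation}\label{eq:Pbound}
P\leq2G+C\tau\eps_jK^{-1-\alpha}.
\end{equation}
If $j=J$, the last term is at most $C\tau\eps_J$. If $j<J$, we absorb it into $G$ as follows. The difference $\psi_j-\psi_{j+1}$ vanishes for $x\leq K$. For $x\geq K$,
\[
\psi_j-\psi_{j+1}\leq x\,\chi\Big(\frac x{16K}\Big)\big(1-\xi(x)\big)\leq CK^{1+\alpha}x^{-\alpha}\big(1-\xi(x)\big),\qquad\min(\tau x,1)\geq\tau .
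\]
Lemma \ref{lem:max}(iii) now gives $G\geq c\tau\eps_jK^{-1-\alpha}$.

In both cases, $P\leq CG+C\tau\eps_J$. We fix $\eps$ small, depending only on $p$. For $d$ large, \eqref{eq:GB} then becomes $\mathcal Q_\Theta\leq-cG+C\tau\eps_J$. This is the claim, since $1-\xi\geq\frac12$ for $x\geq2K$.

\emph{The case $j=0$.} For $x_*\geq1/4$, we have
\[
\int_{x\leq x_*}f(v)|v-v_*|^\gamma\min\big(1,x^{-p-1}\big)\dd v\leq Cx_*^{-\alpha}.
\]
Indeed, $\int f\min(1,x^{-p-1})\leq C$ by the bound on $[f]_p$ and a dyadic sum, which handles the region $x\leq x_*/4$. By \eqref{eq:shell}, the shell $S$ contributes at most $Cx_*^{-1-\alpha}$. Recall that $H(x_*)=0$ unless $x_*\geq1-\delta$. Lemma \ref{lem:point0} and Lemma \ref{lem:max}(i) give $\mathcal Q_\Theta\leq-cG+CP/d$, where now
\[
G=\int f\,\frac{H(x)}x\min(\tau x,1)\,x^{-\alpha}\dd v,\qquad P=\int_{x\geq1/4}f\min(\tau x,1)\,x^{-\alpha}\dd v .
\]
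For $x\geq2$ we have $H(x)/x\geq\frac12$, and so $P\leq2G+C\tau$.

The function $\psi_0-\psi_1$ equals $H$ for $x\leq16$ and is at most $Cx^{-p}$ for $x\geq16$. Thus $\psi_0-\psi_1\leq CH(x)x^{-1-\alpha}$ everywhere. Moreover, $\min(\tau x,1)\geq\tau/2$ on the support of $H$. Since $J\geq1$, Lemma \ref{lem:max}(iii) applies and gives $G\geq c\tau\eps$. We conclude that
\[
\mathcal Q_\Theta\leq-cG+\frac C{\eps d}\,G .
\]
As $\eps$ is already fixed, the claim follows when $d$ is large.
\end{proof}

The main theorem follows by differentiating $N_J$ at a maximum.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the mass $M$ of $f$ is positive. Write $N_J(t)=N_J(f(t))$. Because the energy is bounded, $N_J$ is bounded below on $[0,T]$ by a positive number. On the other hand,
\[
\Phi_{j,w,\lambda}(f)\leq\lambda^{-p}\int_{B_{\sqrt{2\lambda}}(w)}f\dd v\leq\lambda^{-p}\min\big(M,\ \|f\|_{L^\infty}|B_{\sqrt{2\lambda}}|\big).
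\]
Since $d>2p$, the supremum that defines $N_J(t)$ may be restricted to $\lambda$ in a compact subset of $(0,\infty)$ that is independent of $t$. The middle expression then tends to zero as $|w|\to\infty$. The supremum is therefore attained at every time.

By \eqref{eq:weak}, the map $t\mapsto f(t)$ is weakly continuous in $L^1$. Using \eqref{eq:taylor} as in the proof of Theorem \ref{thm:global}, we see that the integrand of the time integral in \eqref{eq:weak} is continuous. So the functions $t\mapsto\Phi_{j,w,\lambda}(f(t))$ are $C^1$, and their derivatives are uniformly bounded for $j\leq J$ and $\lambda$ in our compact set. It follows that $N_J$ is Lipschitz. At any $t\in(0,T)$ where it is differentiable, its derivative equals that of a maximizing $\Phi_{j,w,\lambda}$, which touches it from below.

Fix such a time and such a triple $(j,w,\lambda)$, and let $N=N_J(t)$. The rescaled function
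\[
\tilde f(v)=N^{-1}\lambda^{d/2-p}f\big(t,w+\sqrt\lambda\,v\big)
\]
satisfies \eqref{ass:max}. Lemma \ref{lem:max}(i) gives
\begin{equation}\label{eq:coremass}
N\lambda^p\leq2\int_{B_{\sqrt\lambda}(w)}f\dd v\leq2M .
\end{equation}
Let $\mathcal Q_\Theta$ be the integral of Proposition \ref{prop:main} for $\tilde f$. By \eqref{eq:weak} and the symmetry of $\Delta_\Theta$ in $v$ and $v_*$,
\[
N_J'(t)=\frac{N^2\lambda^{p-\alpha}}{1+\eps_j}\int\mathcal Q_\Theta\dd\beta .
\]
We apply Proposition \ref{prop:main}, return to the original variables, and use \eqref{eq:coremass} in the error term. This gives
\begin{equation}\label{eq:dN}
N_J'(t)\leq-cN\iint_{|v-w|^2\geq2K_j\lambda}f(v)|v-w|^\gamma\min\Big(\frac{\tau|v-w|^2}\lambda,1\Big)\dd v\dd\beta+CA_b\,\eps_J\,N^{1+\alpha/p}M^{1-\alpha/p}.
\end{equation}

By \eqref{eq:equiv} and the boundedness of $f$, the function $N_J$ is bounded on $[0,T]$ uniformly in $J$. The last term in \eqref{eq:dN} therefore tends to zero uniformly as $J\to\infty$. Integrating in time and letting $J\to\infty$, we find that $\sup_JN_J(t)$ is nonincreasing. Finally, \eqref{eq:equiv} yields
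\[
[f(t)]_p\leq2^{p+2}\sup_JN_J(t)\leq2^{p+2}\sup_JN_J(0)\leq4^{p+1}[f_0]_p .\qedhere
\]
\end{proof}

\begin{remark}
Lemmas \ref{lem:pointj} and \ref{lem:point0} are pointwise, and their positive and negative terms were integrated separately. Theorem \ref{thm:main} therefore holds for any measurable kernel $B(|v-v_*|,\cos\Theta)$ that lies between $L^{-1}$ and $L$ times $|v-v_*|^\gamma b(\cos\Theta)$, with $d_0$ depending on $p$ and $L$. Unlike in \cite{ISV}, no derivative of the kernel is involved.
\end{remark}

\subsection{Estimates in terms of the hydrodynamic quantities}
So far we have discarded the negative term in \eqref{eq:dN}. Without cut-off it is superlinear in $N$, and this leads to Theorem \ref{thm:smoothing}. In this subsection we take $p=|\gamma|$, and the constants may depend on all the quantities listed in that theorem.

For the pointwise bound we use the decomposition of the collision operator and the cone of nondegeneracy from \cite{Sil16}. The statement below is \cite[Lemma 7.1]{Sil16} combined with that decomposition; both are recalled in \cite{CS} and \cite{GIS}.

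\begin{lemma}\label{lem:cone}
Assume \eqref{ass:noncutoff}. Let $f\geq0$ be a rapidly decaying $C^2$ function that satisfies the first three bounds in \eqref{ass:hydro}. There are a kernel $\mathcal K_f\geq0$ and a constant $C$ such that
\[
Q(f,f)(v)=\mathrm{p.v.}\int\big(f(v')-f(v)\big)\mathcal K_f(v,v')\dd v'+C\,(f*|\cdot|^\gamma)(v)\,f(v).
\]
For each $v$ there is a cone $\Xi(v)$ with vertex $v$ such that $|\Xi(v)\cap B_R(v)|\geq cR^d\langle v\rangle^{-1}$ for all $R>0$, and
\[
\mathcal K_f(v,v')\geq c\langle v\rangle^{1+\gamma+2s}|v'-v|^{-d-2s}\qquad\text{for }v'\in\Xi(v).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Let $t$, $(j,w,\lambda)$, $N$ and $\tilde f$ be as in the proof of Theorem \ref{thm:main}. We first show that if $N$ is large, then a fixed amount of mass lies in the domain of integration in \eqref{eq:dN}.

The mass of $\tilde f$ in $\{x\leq2\}$ is at most $C$. If $j\geq1$, the same is true in $\{2\leq x\leq2K_j\}$ by Lemma \ref{lem:max}(ii), since $\psi_j^-\geq c$ there. Together with \eqref{eq:coremass}, this gives
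\[
\int_{|v-w|^2\leq2K_j\lambda}f\dd v\leq CN\lambda^p\leq C\int_{B_{\sqrt\lambda}(w)}f\dd v,\qquad\lambda\leq(2M_0/N)^{1/p}.
\]
The bounds on mass, energy and entropy make $f$ uniformly integrable. Hence there is a constant $N_*$, depending on the same quantities as $C$, such that $N\geq N_*$ implies $\lambda\leq1$ and
\[
\int_{|v-w|^2\leq2K_j\lambda}f\dd v\leq\frac{m_0}4 .
\]
At most $m_0/4$ of the mass lies outside $B_{R_0}$, where $R_0^2=4E_0/m_0$. Thus at least $m_0/2$ lies in $B_{R_0}\cap\{|v-w|^2\geq2K_j\lambda\}$.

By \eqref{ass:noncutoff}, we have $\int\min(\tau y,1)\dd\beta\geq cy^s$ for $y\geq2$. Since $\gamma+2s<0$, the first term in \eqref{eq:dN} is at most
\[
-cN\lambda^{-s}\langle w\rangle^{\gamma+2s}.
\]
By \eqref{eq:coremass} and the moment bound, $N\lambda^p\leq C\langle w\rangle^{-q}$, and so $\lambda^{-s}\geq cN^{s/p}\langle w\rangle^{qs/p}$. We have $qs/p\geq|\gamma+2s|$ because $d\geq2p$. For $J$ large enough, the error term in \eqref{eq:dN} can be absorbed, and we obtain
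\[
N_J'\leq-cN_J^{1+s/p}\qquad\text{almost everywhere on }\{N_J\geq N_*\}.
\]
Therefore $[f(t)]_p\leq C(1+t^{-p/s})$. Lemma \ref{lem:potential}, with $\alpha/p=\frac12$, gives the first estimate of the theorem.

Now let $f$ be a classical solution. Let $v$ be a maximum point of $f(t,\cdot)$ and $F=f(t,v)$. By Chebyshev's inequality, the set $\{f>F/2\}\cap B_1(v)$ has measure at most $C\langle v\rangle^{-q}/F$. Define $R$ by $R^d=C_1\langle v\rangle^{1-q}/F$. If $C_1$ is large and $F\geq C_1$, then $R\leq1$, and $f\leq F/2$ on at least half of $\Xi(v)\cap B_R(v)$. The integrand in Lemma \ref{lem:cone} is nonpositive everywhere, so the integral is at most
\[
-cF\langle v\rangle^{\gamma+2s}R^{-2s}=-cC_1^{-2s/d}F^{1+2s/d}\langle v\rangle^{\gamma+2s+2s(q-1)/d}.
\]
The last exponent is zero by the choice of $q$. At a maximum point with $F\geq C_1$, we thus have
\[
\partial_tf(t,v)\leq C\big(1+t^{-|\gamma|/(2s)}\big)F-cF^{1+2s/d}.
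\]
Let $U(t)=A(1+t^{-\kappa})$ with $\kappa=d|\gamma|/(4s^2)$. Since $|\gamma|>2s$,
\[
-\frac{U'}U\leq\frac\kappa t\leq\kappa\big(1+t^{-|\gamma|/(2s)}\big),\qquad U^{2s/d}\geq cA^{2s/d}\big(1+t^{-|\gamma|/(2s)}\big).
\]
For $A$ large, we would get $\partial_tf<U'$ at a first point where $f$ reaches $U$, which is impossible. Hence $f\leq U$ on $(0,T]$.
\end{proof}

\end{document}
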